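\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\p{\partial}
\def\O{\Omega}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\sign{\operatorname{sign}}
\def\1{{\bf 1}}
\def\bP{{\bf P}}
\def\Cc{\mathcal C}
\def\Gg{\mathcal G}
\def\Mm{\mathcal M}
\def\Oo{\mathcal O}
\def\Uu{\mathcal U}
\def\w#1{\langle #1\rangle}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title[Weak solutions of the Buckley--Leverett system]{Global weak solutions of the\\ multidimensional Buckley--Leverett system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

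\begin{abstract}
We prove that the elliptic-hyperbolic system governing two immiscible incompressible fluids in a porous medium without capillarity has a global weak solution, for every initial saturation and in every dimension $d\ge2$. The mobilities are continuous functions subject to a mild nonlinearity condition. Gravity, injection through the boundary and piecewise constant rock properties are allowed. In the presence of gravity, or in dimension two, the solution satisfies the Kruzhkov entropy inequality at every level outside a prescribed dense open set, whose measure can be arbitrarily small. The proof recovers compactness from a degenerate, flux-limited diffusion. A partial regularity theorem then makes it possible to remove this diffusion exactly, by convex integration.
\end{abstract}

\maketitle

\section{Introduction}

Existence proofs for models of porous media flows usually rest on two bounds for a sequence of approximate solutions:\\[3pt]
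$(A)$ a bound on the space gradient of a nonlinear function of the unknown;\\[1pt]
$(B)$ a weak bound on the time derivative of the conserved quantity.\\[3pt]
Lemmas of Aubin--Lions type turn these bounds into strong compactness. Andreianov, Canc\`es and Moussa \cite{ACM} extended this mechanism to maximal monotone nonlinearities and to a wide class of discretizations.

In two-phase flows, bound $(A)$ is supplied by capillarity. At the scale of a reservoir, capillarity is commonly neglected and $(A)$ is lost altogether. The existence of weak solutions for general data has remained open for the resulting model in several space dimensions (see \cite{CN,CKMR,CMRW}). The purpose of this paper is to prove it.

\subsection{The Buckley--Leverett system and known results}

Throughout, $\O\subset\R^d$ is a bounded connected Lipschitz domain, $d\ge2$, $T>0$ is arbitrary, $Q_T=\O\times(0,T)$ and $\Sigma_T=\p\O\times(0,T)$. Two phases with saturations $s$ and $1-s$ have the Darcy fluxes $-\lambda_1(s)(\nabla p-g)$ and $-\lambda_2(s)\nabla p$. Here $g\in\R^d$ is the gravity vector multiplied by the difference of the densities. In terms of the total flux $v$, the conservation of the two phases is the Buckley--Leverett system \cite{BL}
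\be\label{eq:BL}
\p_ts+\div\big(f(s)v+h(s)g\big)=0,\qquad \div v=0,\qquad \mu(s)v-f(s)g=-\nabla p,
\ee
where $\mu=1/(\lambda_1+\lambda_2)$, $f=\mu\lambda_1$ and $h=\mu\lambda_1\lambda_2$. We write $\Phi(s,v)=f(s)v+h(s)g$. The natural estimates are $0\le s\le1$ and an $L^2$ bound on $v$. They do not allow one to pass to the limit in the nonlinear terms.

\smallskip
\noindent$\bullet$ With capillarity the system is elliptic-parabolic, and existence is classical \cite{KS,AD,Chen}.

\smallskip
\noindent$\bullet$ If $d=1$, or if $\mu$ is constant and $g=0$, the field $v$ does not depend on $s$. One is left with a scalar conservation law, for which we refer to \cite{Kr,EGH}.

\smallskip
\noindent$\bullet$ For the coupled system, Luckhaus and Plotnikov \cite{LP} gave sufficient conditions for the strong convergence of viscous approximations. They assume $f''\ne0$, which excludes the usual S-shaped fractional flows. Existence is also known when Darcy's law is replaced by a law of Brinkman type that regularizes $v$ \cite{CN,CKMR,CMRW}.

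\smallskip
\noindent$\bullet$ For the incompressible porous media equation and the Muskat problem, the transport is linear in $s$. Weak solutions of these models were built by convex integration in \cite{CFG,Sz,CCF}, and in \cite{Me,LM} for unequal viscosities. The mixing solutions of these works start from a flat interface, or from a regular one for a short time. For linear mobilities and equal viscosities, local entropy solutions of \eqref{eq:BL} issued from an analytic interface are obtained in \cite{CFGe}.

\subsection{Main result and description of our approach}

We make the following assumptions.
\begin{enumerate}[({\bf A}1)]
\item The functions $f,h,\mu$ are continuous on $[0,1]$, $\mu>0$, $f$ is nondecreasing, $f(0)=0$, $f(1)=1$ and $h(0)=h(1)=0$.
\item The functions $1,f,\mu$ are linearly independent on every nontrivial interval.
\item The initial saturation is $s_0\in L^\infty(\O;[0,1])$. The total boundary flux is $q\in L^2(\p\O)$, with $\int_{\p\O}q=0$. The fraction of the first phase in the injected fluid is $c_{\rm in}\in L^\infty(\Sigma_T;[0,1])$.
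\end{enumerate}
Assumption ({\bf A}2) says that no arc of the curve $s\mapsto(\lambda_1(s),\lambda_2(s))$ lies on a straight line. Together with ({\bf A}1), it implies that $f$ is strictly increasing.

\begin{Def}\label{def:weak}
A weak solution of \eqref{eq:BL} consists of $s\in L^\infty(Q_T;[0,1])$, $v\in L^\infty(0,T;L^2(\O)^d)$ and $p\in L^\infty(0,T;H^1(\O))$ such that $\mu(s)v-f(s)g=-\nabla p$ a.e.,
\be\label{eq:weak-v}
\int_\O v\cdot\nabla\varphi=\int_{\p\O}q\varphi\qquad\forall\varphi\in H^1(\O),\ \text{for a.e. }t,
\ee
and $F=\Phi(s,v)$ satisfies, for some $c_{\rm out}\in L^\infty(\Sigma_T;[0,1])$ and all $\varphi\in C_c^\infty(\overline\O\times[0,T))$,
\be\label{eq:weak-s}
\iint_{Q_T}(s\,\p_t\varphi+F\cdot\nabla\varphi)+\int_\O s_0\varphi(\cdot,0)=\iint_{\Sigma_T}(c_{\rm out}q^+-c_{\rm in}q^-)\varphi .
\ee
\end{Def}

The composition $c_{\rm out}$ of the produced fluid is part of the unknown. We always use the representative of $s$ that is weakly continuous from $[0,T]$ to $L^2(\O)$. The \emph{Kruzhkov inequality at level $k$} reads
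\be\label{eq:Kr}
\iint_{Q_T}\Big(|s-k|\,\p_t\varphi+\sign(s-k)\big(F-\Phi(k,v)\big)\cdot\nabla\varphi\Big)+\int_\O|s_0-k|\varphi(\cdot,0)\ge0 .
\ee

\begin{thm}\label{thm:main}
Assume {\rm({\bf A}1)--({\bf A}3)}, and let $O$ be any dense open subset of $(0,1)$. Then \eqref{eq:BL} has a weak solution such that:
\begin{enumerate}[(i)]
\item $s(t)\to s_0$ strongly in $L^2(\O)$ as $t\to0$;
\item if $g\neq0$ or $d=2$, then \eqref{eq:Kr} holds for every $k\in[0,1]\setminus O$ and every nonnegative $\varphi\in C_c^\infty(\O\times[0,T))$;
\item if $g=0$ and $d\ge3$, the same is true provided $\p_t\varphi\le0$.
\end{enumerate}
\end{thm}

\begin{rem}
The set $O$ can have arbitrarily small measure and can avoid any given finite set of levels. The integrands in \eqref{eq:Kr} are continuous in $k$, uniformly in $s$. Hence \eqref{eq:Kr} also holds for $k\in O$, up to an error that tends to zero with $|O|$.

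For the same reason, the set of levels at which \eqref{eq:Kr} holds is closed. Replacing ``small measure'' by ``measure zero'' would therefore amount to constructing a full entropy solution, and that problem remains open. We do not claim that our solutions are unique, or that they are vanishing capillarity limits.
\end{rem}

The idea is to add a diffusion to \eqref{eq:BL} and never let it tend to zero. We call the components of $O$ \emph{gaps}, and we set
$$\w v=|v|+|g|,\qquad Z(\zeta)=\zeta/\sqrt{1+|\zeta|^2}.$$
We modify $f,h,\mu$ inside the gaps and consider, in a relaxed sense, the equation
\be\label{eq:model}
\p_ts+\div\big(\tilde f(s)v+\tilde h(s)g\big)=\div\big(w(s)\w vZ(\nabla s)\big),
\ee
coupled with the modified Darcy law. The function $w\ge0$ is small, and it is positive exactly on $O$. Three facts are combined.

First, since $O$ is dense, \eqref{eq:model} provides enough of bound $(A)$ for compactness. Second, the added flux is bounded by $w(s)\w v$ whatever the size of $\nabla s$. Thanks to ({\bf A}2), such a flux is produced by a fine mixture of three saturations taken in the closure of one gap, each obeying the \emph{original} laws. Third, almost every point where $w(s)\w v>0$ has a neighborhood in which $s$ oscillates little and the flow is almost uniform at every scale. This is the regularity needed to insert the mixtures. Since $|s-k|$ is affine on each gap when $k\notin O$, the insertion does not affect \eqref{eq:Kr}.

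Several tools are borrowed. The convex integration follows the in-approximation method of M\"uller and \v Sver\'ak \cite{MS}, in the setting of De Lellis and Sz\'ekelyhidi \cite{DS}. The balls that describe mixtures of two states come from \cite{Sz,Me}. Convex integration gives existence for all data for the Euler equations \cite{Wi,DW}. There the relaxed constraint is convex, so that rough subsolutions can be mollified; ours is not convex, and this is why partial regularity is needed. De Giorgi's iteration was used for equations with linear growth in \cite{DGK}. The use of a restricted set of values and levels is reminiscent of Dafermos' polygonal method \cite{Da}.

Mixtures are studied in \S\ref{sec:mix}, compactness in \S\ref{sec:comp} and partial regularity in \S\ref{sec:reg}. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof} and extended to heterogeneous media in \S\ref{sec:hetero}.

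\subsection{An example: Corey mobilities}

Let $\lambda_1(s)=s^{n_1}/\nu_1$ and $\lambda_2(s)=(1-s)^{n_2}/\nu_2$, with exponents $n_1,n_2\ge1$ and viscosities $\nu_1,\nu_2>0$. A linear relation between $1,\lambda_1,\lambda_2$ on an interval makes $s^{n_1-1}$ and $(1-s)^{n_2-1}$ proportional, which forces $n_1=n_2=1$. Apart from this case, Theorem~\ref{thm:main} applies to all exponents, viscosities and densities. The choice $f(s)=s$, $h=0$, with $\mu$ affine on no interval, covers miscible displacement without diffusion.

\section{Mixtures and convex integration}\label{sec:mix}

\subsection{The linear system}

For $z=(s,F,v,\xi)\in\R\times(\R^d)^3$, consider
\be\label{eq:L}
\p_ts+\div F=0,\qquad\div v=0,\qquad\curl\xi=0,
\ee
where $\curl\xi=(\p_i\xi_j-\p_j\xi_i)_{i,j}$, and set $N(z)=\xi\cdot v$. For an open set $\Oo\subset\R^{d+1}$, let $X(\Oo)$ be the closed subspace of $L^2(\R^{d+1})$ made of the fields that solve \eqref{eq:L} in $\R^{d+1}$ and vanish outside $\Oo$.

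A \emph{cylinder} is a set $B\times I\Subset Q_T$, with $B$ an open ball and $I$ an open interval. If $\Oo$ lies in a cylinder and $z\in L^2(Q_T)$ solves \eqref{eq:L}, then
\be\label{eq:null}
\int_\Oo N(z+\phi)=\int_\Oo N(z)\qquad\forall\phi\in X(\Oo).
\ee
Indeed, for a.e.\ $t$ the last component of $\phi$ is the gradient of a function of $H^1_0(B)$, and its third component is orthogonal to every field that is a gradient near $\overline B$.

A set is \emph{lamination convex} if it contains the segment $[z_0,z_1]$ whenever it contains $z_0,z_1$ and $N(z_1-z_0)=0$. The sections $\{v=\text{const}\}$ of such a set are convex. The smallest lamination convex set containing $S$ is denoted by $S^{lc}$. It is obtained by adding segments repeatedly, so it is open if $S$ is open.

A \emph{material} is a point $P=(\sigma,f,h,\mu)\in\R^3\times(0,\infty)$. Its states are
$$z(P,v)=(\sigma,\ fv+hg,\ v,\ \mu v-fg),\qquad v\in\R^d.$$
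The physical materials are $P(s)=(s,f(s),h(s),\mu(s))$, and we set $K=\{z(P(s),v):s\in[0,1],\ v\in\R^d\}$. Locally, \eqref{eq:BL} means that $z$ solves \eqref{eq:L} and takes its values in $K$. There are constants $C_1,C_2$ such that
\be\label{eq:coer}
|z|^2\le C_1N(z)+C_2\qquad\forall z\in K^{lc}.
\ee
This is clear on $K$. It extends to $K^{lc}$ because $N$ is affine on the segments above.

\subsection{Mixtures of three materials}

A triple $\bP=(P_1,P_2,P_3)$ of materials is \emph{nondegenerate} if $\sigma_1<\sigma_2<\sigma_3$ and the three points $(f_i,\mu_i)$ are not collinear. We set $K(\bP)=\{z(P_i,v):1\le i\le 3,\ v\in\R^d\}$.

For each of the three pairs $\alpha=(i,j)$ with $i<j$, write $[f]_\alpha=f_j-f_i$, $[\mu]_\alpha=\mu_j-\mu_i$ and $\bar\mu_\alpha=(\mu_i+\mu_j)/2$. Define
$$
D_\alpha(v)=\frac{[f]_\alpha g-[\mu]_\alpha v}{4\bar\mu_\alpha},\qquad
P_\alpha=\frac{P_i+P_j}2+\frac{\big(0,\,-[f]_\alpha[\mu]_\alpha,\,[f]_\alpha^2,\,-[\mu]_\alpha^2\big)}{8\bar\mu_\alpha}.
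$$
Since $|[\mu]_\alpha|<2\bar\mu_\alpha$, the second and fourth components of $P_\alpha$ lie between those of $P_i$ and $P_j$. For $e\in\R^d$ and $D=D_\alpha(v)+e$, a direct computation gives
\begin{gather}
\tfrac12z(P_i,v-D)+\tfrac12z(P_j,v+D)=z(P_\alpha,v)+\tfrac12\big(0,[f]_\alpha e,0,[\mu]_\alpha e\big),\label{eq:mid}\\
N\big(z(P_j,v+D)-z(P_i,v-D)\big)=4\bar\mu_\alpha\big(|e|^2-|D_\alpha(v)|^2\big).\label{eq:sphere}
\end{gather}
Let $\Delta$ be the open simplex of the families $\pi=((\pi_i),(\pi_\alpha))$ of six positive weights with sum one, and let $P^\pi=\sum_i\pi_iP_i+\sum_\alpha\pi_\alpha P_\alpha$. We define $U(\bP)$ as the set of the points
\be\label{eq:U}
z=z(P^\pi,v)+\tfrac12\sum_\alpha\pi_\alpha\big(0,[f]_\alpha e_\alpha,0,[\mu]_\alpha e_\alpha\big),
\ee
where $\pi\in\Delta$, $v\in\R^d$, $|e_\alpha|<|D_\alpha(v)|$ for two of the pairs, and $e_\alpha=0$ for the third one.

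\begin{lem}\label{lem:U}
For nondegenerate triples, the following properties hold.
\begin{enumerate}[(i)]
\item The condition $z\in U(\bP)$ is open in $(\bP,z)$.
\item There is $c>0$, depending only on $\bP$, such that for every $v$ at least two pairs satisfy $|D_\alpha(v)|\ge c\w v$. In particular, $z(P^\pi,v)\in U(\bP)$ if $\pi\in\Delta$ and $\w v>0$.
\item The point \eqref{eq:U} belongs to
$$\big\{z(P_i,v'):\ 1\le i\le3,\ \w{v'}>0,\ |v'-v|\le2\max\nolimits_\alpha|D_\alpha(v)|\big\}^{lc}.$$
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $([f]_\alpha,[\mu]_\alpha)$ of two distinct pairs are linearly independent. Hence $v$ and $g$ are linear combinations of any two of the $D_\alpha(v)$, which gives (ii).

For (i), let $(\bP',z')$ be close to $(\bP,z)$, and take for $v'$ the third component of $z'$. A small transfer of weight between $\pi_1$ and $\pi_3$ matches the first component of $z'$. By the same linear independence, a small change of the two free vectors $e_\alpha$ then matches the second and fourth components. The strict inequalities persist.

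For (iii), let $H$ be the hull in the statement. If $|e|=|D_\alpha(v)|$, then $|D|\le2|D_\alpha(v)|$. Moreover $\w{v\pm D}>0$, because for $g=0$ we have $v\neq0$ and $2|D_\alpha(v)|<|v|$. By \eqref{eq:sphere}, the point \eqref{eq:mid} lies in $H$. The section of $H$ at $v$ is convex, so this remains true for $|e|\le|D_\alpha(v)|$. Finally, \eqref{eq:U} is a convex combination of such points and of the $z(P_i,v)$, all in the same section.
\end{proof}

\subsection{From mixtures to exact solutions}

Let $\bP$ be a nondegenerate triple of physical materials, and let $\Uu=U(\bP)^{lc}$. This is an open subset of $K^{lc}$. A field is \emph{essentially continuous} at $y$ if its essential oscillation on small balls centered at $y$ tends to zero with the radius. We call a field $z$ \emph{tame} in $\Oo$ if, for a.e.\ $y\in\Oo$, it is essentially continuous at $y$ and $z(y)\in\Uu$.

\begin{prop}\label{prop:ci}
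Let $z\in L^2(Q_T)$ solve \eqref{eq:L} and be tame in an open subset $\Oo$ of a cylinder. Then there is $\phi\in X(\Oo)$ such that $z+\phi\in K(\bP)$ a.e.\ in $\Oo$.
\end{prop}

\begin{proof}
Let $\square=(0,1)^{d+1}$ and $\rho=\min\{1,\operatorname{dist}(\cdot,K(\bP))\}$. For $z_0\in\Uu$, set
$$E(z_0)=\inf\Big\{\int_\square\rho(z_0+\phi):\ \phi\in X(\square)\cap C_c^\infty(\square),\ z_0+\phi(\square)\subset\Uu\Big\}.$$
Then $E$ is upper semicontinuous and $E\le\rho$.

\smallskip
\emph{Step 1. Let $z$ be tame in a bounded open set $\Oo$, and let $\eps>0$. There are $\phi_m\in X(\Oo)\cap C_c^\infty(\Oo)$, tending weakly to $0$ in $L^2$, such that $z+\phi_m$ is tame and}
$$\int_\Oo\rho(z+\phi_m)\le\int_\Oo E(z)+\eps.$$
Let $y$ be a point of essential continuity of $z$ with $z(y)\in\Uu$, which is also a Lebesgue point of $z$ and $E(z)$. Take an almost optimal $\phi$ for $E(z(y))$. It has mean zero by \eqref{eq:L}, and $z(y)+\phi(\square)$ is a compact subset of $\Uu$. Divide a small cube centered at $y$ into $m^{d+1}$ equal cubes, and add to $z$ a rescaled copy of $\phi$ on each of them. If the cube is small enough, independently of $m$, the new field takes its values in a compact subset of $\Uu$ on the cube. Moreover, the mean of $\rho$ of the new field exceeds the mean of $E(z)$ by as little as we wish. By Vitali's theorem, finitely many disjoint such cubes cover $\Oo$ up to a set of arbitrarily small measure, and the claim follows. If $z$ is continuous and $\Uu$-valued everywhere, so is $z+\phi_m$.

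\smallskip
\emph{Step 2. The open set $\{E<\eps\}$ is lamination convex.}
Let $z_0,z_1$ be in this set, with $N(z_1-z_0)=0$, and let $z_\lambda=(1-\lambda)z_0+\lambda z_1$ with $0<\lambda<1$. Write $z_1-z_0=(\hat s,\hat F,\hat v,\hat\xi)$. Moving the first components of $z_0,z_1$ slightly while keeping $z_\lambda$ fixed, we can assume $\hat s\ne0$. Since $d\ge2$, there are a unit vector $\nu$ and $b\in\R$ with $\hat\xi=b\nu$ and $\hat v\cdot\nu=0$.

Take a smooth periodic function $H$ such that $H'\in[-\lambda,1-\lambda]$, with $H'\in\{-\lambda,1-\lambda\}$ on most of the period. Take $\chi\in C_c^\infty(\square;[0,1])$ equal to $1$ on most of $\square$. Set
\begin{gather*}
\psi=n^{-1}\chi\,H\big(n(\nu\cdot x-t\,\hat F\cdot\nu/\hat s)\big),\\
\phi=\big(\hat s\,\p_\nu\psi,\ \ \hat F\p_\nu\psi-(\hat s\,\p_t\psi+\hat F\cdot\nabla\psi)\nu,\ \ \hat v\,\p_\nu\psi-(\hat v\cdot\nabla\psi)\nu,\ \ b\nabla\psi\big).
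\end{gather*}
Then $\phi$ solves \eqref{eq:L}, and $\phi=\chi H'\,(z_1-z_0)+O(1/n)$ uniformly. For large $n$, the field $z_\lambda+\phi$ stays close to $[z_0,z_1]\subset\Uu$, and it is close to $z_0$ or $z_1$ on most of $\square$. We can thus ensure that $\int_\square E(z_\lambda+\phi)<\eps$. Step 1 gives $E(z_\lambda)<\eps$.

\smallskip
\emph{Step 3. $E=0$ on $\Uu$.}
Let $z_0\in U(\bP)$ and $\eps>0$. Take $\pi^i\in\Delta$ close to the vertex corresponding to $P_i$, and set $\bP'=(P^{\pi^1},P^{\pi^2},P^{\pi^3})$. By Lemma~\ref{lem:U}(i), $z_0\in U(\bP')$. By (iii), $z_0$ is in the hull of a set of points $z(P^{\pi^i},v')$ with $\w{v'}>0$ and $v'$ in a fixed bounded set. These points belong to $U(\bP)$ by (ii), and they satisfy $\rho<\eps$ if $\bP'$ is close enough to $\bP$. Step 2 gives $E(z_0)<\eps$. Hence $E=0$ on $U(\bP)$, and on $\Uu$ by Step 2 again.

\smallskip
\emph{Step 4.} Start from $z^0=z$. Steps 1 and 3 give tame fields $z^{n+1}=z^n+\phi^n$, with $\phi^n\in X(\Oo)$, such that $\int_\Oo\rho(z^{n+1})\le2^{-n}$ and $|\int_\Oo z^m\cdot\phi^n|\le2^{-n}$ for all $m\le n$. By \eqref{eq:null} and \eqref{eq:coer}, this sequence is bounded in $L^2(\Oo)$. For $n>m$ we have
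$$\|z^n-z^m\|^2=\|z^n\|^2-\|z^m\|^2+O(2^{-m}).$$
This shows first that $\|z^n\|$ converges, and then that $(z^n)$ is a Cauchy sequence. Its limit takes its values in the closed set $K(\bP)$.
\end{proof}

\subsection{The effective coefficients}\label{ssec:eff}

Let $O$ be a dense open subset of $(0,1)$, and let $(a_1,a_3)$ be a gap. By ({\bf A}2), there is $a_2\in(a_1,a_3)$ such that $\bP=(P(a_1),P(a_2),P(a_3))$ is nondegenerate. In $\overline\Delta$, join the vertex of $P_1$ to the barycenter, and the barycenter to the vertex of $P_3$, by two segments. The first component of $P^\pi$ increases strictly from $a_1$ to $a_3$ along this path, so we use it as the parameter $s$. Set
$$\tilde P(s)=(s,\tilde f(s),\tilde h(s),\tilde\mu(s))=P^{\pi(s)}\ \text{ in the gap},\qquad\tilde P(s)=P(s)\ \text{ for }s\notin O,$$
and $\tilde\Phi(s,v)=\tilde f(s)v+\tilde h(s)g$. The maximum of $|\tilde P-P|$ on a gap tends to zero with the length of the gap, so $\tilde P$ is continuous on $[0,1]$. Moreover $0\le\tilde f\le1$, $\min\mu\le\tilde\mu\le\max\mu$, and $\tilde h$ is bounded independently of $O$.

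For $s_*\in O$ and $\gamma>0$, let $\Gamma(s_*,\gamma)$ be the set of the points $z$ such that
$$|s-s_*|<\gamma,\qquad|F-\tilde\Phi(s_*,v)|<\gamma\w v,\qquad|\xi-\tilde\mu(s_*)v+\tilde f(s_*)g|<\gamma\w v .$$

\begin{lem}\label{lem:w}
There is $w\in C([0,1];[0,1])$, independent of $g$ and positive exactly on $O$, such that $\Gamma(s_*,4w(s_*))\subset U(\bP)$ for all $s_*\in O$. Here $\bP$ is the triple of the gap containing $s_*$.
\end{lem}

\begin{proof}
The map $\tilde P$ is Lipschitz on each gap. For small $\gamma$ and $z\in\Gamma(s_*,\gamma)$, we therefore have $z-z(\tilde P(s),v)=(0,F',0,\xi')$ with $|F'|+|\xi'|\le C\gamma\w v$. Using the two pairs given by Lemma~\ref{lem:U}(ii), we solve \eqref{eq:U} with $\pi=\pi(s)$ and $|e_\alpha|\le C'\gamma\w v$. Thus $z\in U(\bP)$ if $\gamma$ is below a threshold that is locally uniform in $s_*\in O$. A partition of unity gives a positive continuous function on $O$ below this threshold and below $1$. We obtain $w$ by multiplying it by $\frac14\operatorname{dist}(\cdot,[0,1]\setminus O)$.
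\end{proof}

\section{The flux-limited problem and its compactness}\label{sec:comp}

In order to attain the initial datum strongly, we refine the gaps as $t\to0$. For $\ell\ge0$, on the time interval $I_\ell=(2^{-\ell-1}T,2^{-\ell}T)$ we use the functions $\tilde f,\tilde h,\tilde\mu,w$ associated with $O_\ell=O\setminus2^{-\ell}\mathbb Z$. We omit this dependence on time from the notation, and we extend these functions by constants outside $[0,1]$.

\subsection{Approximate solutions and {\em a priori} estimates}

Given a measurable function $\sigma$ on $\O$, the Lax--Milgram lemma provides a unique $v=V[\sigma]$ satisfying \eqref{eq:weak-v} and $\tilde\mu(\sigma)v-\tilde f(\sigma)g\in\nabla H^1(\O)$. The difference of two such fields is orthogonal to gradients. Hence
\be\label{eq:stab}
\begin{gathered}
\|V[\sigma]\|_{L^2}\le C,\\
\|V[\sigma']-V[\sigma]\|_{L^2}\le C\big\|(\tilde\mu(\sigma')-\tilde\mu(\sigma))V[\sigma]-(\tilde f(\sigma')-\tilde f(\sigma))g\big\|_{L^2}.
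\end{gathered}
\ee
The map $Z$ is monotone, $|Z|\le1$, and $Z(\zeta)\cdot\zeta\ge(|\zeta|-1)^+$.

\begin{lem}\label{lem:approx}
For $\eps\in(0,1)$, there is $s\in W:=L^2(0,T;H^1(\O))\cap H^1(0,T;H^1(\O)')$ with $s(0)=s_0$ and $0\le s\le1$ such that, for a.e.\ $t$ and all $\varphi\in H^1(\O)$,
\be\label{eq:approx}
(\p_ts,\varphi)=\int_\O\big(\tilde\Phi(s,v)-w(s)\w vZ(\nabla s)-\eps\nabla s\big)\cdot\nabla\varphi-\int_{\p\O}(\tilde f(s)q^+-c_{\rm in}q^-)\varphi,
\ee
where $v=V[s]$. Moreover, with $C$ independent of $\eps$,
\be\label{eq:diss}
\iint_{Q_T}\big(\eps|\nabla s|^2+w(s)\w v|\nabla s|\big)\le C.
\ee
\end{lem}

\begin{proof}
Given $(\sigma,\sigma^b)\in Y=L^2(Q_T)\times L^2(\Sigma_T)$, replace $s$ by $\sigma$ in $\tilde\Phi$, $w$ and $V$, and by $\sigma^b$ in the boundary term. The resulting monotone parabolic problem has a unique solution $s$ \cite[Ch.~2]{Li}, bounded in $W$ independently of $(\sigma,\sigma^b)$. Testing the difference of two equations by the difference of the solutions, and using \eqref{eq:stab} and the monotonicity of $Z$, we see that $s\in L^2(0,T;H^1(\O))$ depends continuously on $(\sigma,\sigma^b)$. The map $s\mapsto(s,s|_{\Sigma_T})$ is compact from $W$ to $Y$. Schauder's theorem gives a solution of \eqref{eq:approx}.

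Take $\varphi=(s-1)^+$ and use \eqref{eq:weak-v}. The right-hand side of \eqref{eq:approx} is at most $\int_{\p\O}(c_{\rm in}-1)q^-(s-1)^+\le0$, so $s\le1$. The choice $\varphi=\min\{s,0\}$ gives $s\ge0$. Finally, take $\varphi=s$. The integral
$$\int_\O\tilde\Phi(s,v)\cdot\nabla s=\int_{\p\O}\Big(q\int_0^s\tilde f+g\cdot{\bf n}\int_0^s\tilde h\Big)$$
is bounded, and \eqref{eq:diss} follows.
\end{proof}

Let $S$ be convex, $C^1$ and piecewise $C^2$, and let $k\in[0,1]$. Testing \eqref{eq:approx} by $S'(s)\varphi$ and using $\div v=0$, we obtain
\be\label{eq:ent}
\p_tS(s)+\div\Psi-\eps\Delta S(s)+S''(s)\,w(s)\w v\,(|\nabla s|-1)^+\le0
\ee
in $\O\times[0,T)$, with initial value $S(s_0)$. Here
$$\Psi=S'(s)\big(\tilde\Phi(s,v)-\tilde\Phi(k,v)-w(s)\w vZ(\nabla s)\big)-\int_k^sS''(r)\big(\tilde\Phi(r,v)-\tilde\Phi(k,v)\big)\,dr.$$
In particular,
\be\label{eq:Psi}
|\Psi|\le C|S'(s)|\w v\qquad\text{if }S'(k)=0 .
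\ee

\subsection{Compactness of the approximate solutions}

Fix $1<r<d/(d-1)$ and a ball $B$. Bounded sets of measures on $B$ are precompact in $W^{-1,r}(B)$. We also use the following consequence of the Calder\'on--Zygmund estimates.
\begin{enumerate}
\item[(DC)] If $(X_n)$ is bounded in $L^2(B)^d$, and $(\div X_n)$ and $(\curl X_n)$ are precompact in $W^{-1,r}(B)$, then $(X_n)$ is precompact in $L^r_{\rm loc}(B)^d$.
\end{enumerate}
For a sequence $\eps_n\to0$, let $s_n,v_n$ be given by Lemma~\ref{lem:approx}, and set $\xi_n=\tilde\mu(s_n)v_n-\tilde f(s_n)g$.

\begin{prop}\label{prop:comp}
Along a subsequence, $s_n(t)\rightharpoonup\bar s(t)$ and $s_n(t)^2\rightharpoonup\overline{s^2}(t)$ in $L^2(\O)$ for every $t$. The function $\bar s$ is weakly continuous in time, and $\bar s(t)\to s_0$ in $L^2(\O)$ as $t\to0$.

Set $\bar v=V[\bar s]$ and $\bar\xi=\tilde\mu(\bar s)\bar v-\tilde f(\bar s)g$. There is a set $\Gg\subset\bigcup_\ell I_\ell$ of full measure such that, for all $t\in\Gg$ and all $t_n\to t$,
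\be\label{eq:good}
s_n(t_n)\to\bar s(t)\ \text{ in }L^2(\{\w{\bar v(t)}>0\}),\qquad(v_n,\xi_n)(t_n)\to(\bar v,\bar\xi)(t)\ \text{ in }L^2(\O).
\ee
In particular, the restriction of $(\bar v,\bar\xi)$ to $\Gg$ is continuous with values in $L^2(\O)$.
\end{prop}

\begin{proof}
\emph{Time compactness.} The derivatives $\p_ts_n$ are bounded in $L^2(0,T;H^1(\O)')$. Hence a subsequence satisfies $s_n(t_n)\rightharpoonup\bar s(t)$ whenever $t_n\to t$, with $\bar s$ weakly continuous.

By \eqref{eq:ent}, for each nonnegative $\varphi\in C_c^\infty(\O)$ there is $C_\varphi$ such that $t\mapsto\int s_n(t)^2\varphi-C_\varphi t$ is nonincreasing. Apply Helly's theorem to a countable family of such $\varphi$ with dense span in $L^2$. This defines $\overline{s^2}(t)$ for all $t$. Outside the countable set where one of the monotone limits jumps, we have $s_n(t_n)^2\rightharpoonup\overline{s^2}(t)$ for all $t_n\to t$. Moreover $\int\bar s(t)^2\varphi\le\int s_0^2\varphi+C_\varphi t$, which gives the strong continuity at $t=0$.

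Let $\Gg$ consist of the times $t\in\bigcup_\ell I_\ell$, outside this countable set, for which
$$\liminf_n\int_\O w(s_n)\w{v_n}|\nabla s_n|(t)<\infty.$$
It has full measure by \eqref{eq:diss} and Fatou's lemma.

\smallskip
\emph{Space compactness.} Fix $t\in\Gg\cap I_\ell$ and a subsequence along which these integrals are bounded. Let $\mathcal A$ be the set of the $C^1$ functions $a$ on $[0,1]$ such that $a'$ has compact support in $O_\ell$. They satisfy $|a'|\le C_aw$. Since $O_\ell$ is dense, $\mathcal A$ is dense in $C([0,1])$: in each interval of a fine partition, the required increment can be made inside $O_\ell$.

If $g\ne0$, then $a(s_n(t))$ is bounded in $W^{1,1}(\O)$ for $a\in\mathcal A$. Approximating the identity, we get $s_n(t)\to\bar s(t)$ strongly.

If $g=0$, then $\div(a(s_n)v_n)$ and $\curl(a(s_n)\tilde\mu(s_n)v_n)$ are bounded in $L^1(\O)$ at time $t$, for $a\in\mathcal A$. Given $b\in C([0,1])$, approximate $b$ and $b/\tilde\mu$ uniformly by elements of $\mathcal A$. This shows that (DC) applies to $b(s_n)v_n$ on every ball in $\O$. Along a further subsequence, $v_n(t)$ and $s_n(t)v_n(t)$ thus converge a.e. Let $v'$ be the limit of $v_n(t)$. Then $s_n(t)\to\bar s(t)$ a.e.\ on $\{v'\ne0\}$, and $\xi_n(t)\to\tilde\mu(\bar s(t))v'$ a.e.\ and weakly in $L^2$. Therefore $v'=\bar v(t)$.

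In both cases, $\overline{s^2}(t)=\bar s(t)^2$ on $\{\w{\bar v(t)}>0\}$. This identity does not depend on the subsequence, and it gives the first convergence in \eqref{eq:good}. The second one follows from \eqref{eq:stab} with $\sigma=\bar s(t)$. The last assertion follows from \eqref{eq:good} by a diagonal argument.
\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{prop:sub}
There is a field $\bar F$ with
\be\label{eq:Fbar}
|\bar F-\tilde\Phi(\bar s,\bar v)|\le w(\bar s)\w{\bar v}\qquad\text{a.e. in }Q_T
\ee
such that $\bar z=(\bar s,\bar F,\bar v,\bar\xi)$ satisfies \eqref{eq:weak-v} and \eqref{eq:weak-s}. It satisfies \eqref{eq:Kr} for all $k\in[0,1]\setminus O$ and all nonnegative $\varphi\in C_c^\infty(\O\times[0,T))$ with $\p_t\varphi\le0$. The last restriction can be dropped if $\w{\bar v}>0$ a.e.
\end{prop}

\begin{proof}
Let $b$ be bounded, continuous in $s$, and independent of time on each $I_\ell$. By \eqref{eq:good} and dominated convergence, the products of $b(s_n)$ with $v_n$, $g$ and $\w{v_n}$ converge in $L^2(Q_T)$ to the products of $b(\bar s)$ with $\bar v$, $g$ and $\w{\bar v}$. Let $\bar Z$ and $c_{\rm out}$ be weak-$*$ limits of $Z(\nabla s_n)$ and $\tilde f(s_n)|_{\Sigma_T}$. Since $\eps_n\nabla s_n\to0$ in $L^2$, we obtain \eqref{eq:weak-s} with $\bar F=\tilde\Phi(\bar s,\bar v)-w(\bar s)\w{\bar v}\bar Z$.

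Let $k\notin O$, so that $\tilde P(k)=P(k)$ and $w(k)=0$ at all times. As $S$ tends to $|\cdot-k|$ in \eqref{eq:ent}, the flux $\Psi$ tends to
$$\sign(s_n-k)\big(\tilde\Phi(s_n,v_n)-\Phi(k,v_n)-w(s_n)\w{v_n}Z(\nabla s_n)\big).$$
All the functions of $s_n$ that occur here are continuous, so this flux converges weakly to the one in \eqref{eq:Kr}. Any weak limit of $|s_n-k|$ is at least $|\bar s-k|$, with equality on $\{\w{\bar v}>0\}$. The conclusion follows.
\end{proof}

\section{Partial regularity}\label{sec:reg}

Define the \emph{mixing set}
$$\Mm=\{(x,t)\in Q_T:\ w(\bar s)\w{\bar v}>0\}.$$
By \eqref{eq:Fbar}, we have $\bar z\in K$ a.e.\ outside $\Mm$. So far $\Mm$ is only a measurable set, whereas Proposition~\ref{prop:ci} requires open sets. This section is devoted to the following result.

\begin{prop}\label{prop:reg}
For a.e.\ $(x_0,t_0)\in\Mm$ and every $\eta>0$, there are a cylinder $B\times I$ containing $(x_0,t_0)$, with $I$ inside some $I_\ell$, and a constant $c>0$ such that:
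\begin{enumerate}[(i)]
\item $|\bar s-\bar s(x_0,t_0)|\le\eta$ a.e.\ in $B\times I$;
\item for a.e.\ $t\in I$ and every ball $B(x,\rho)\subset B$, there is $V\in\R^d$ with
$$\w V\ge c\sqrt\rho,\qquad\fint_{B(x,\rho)}|\bar v(t)-V|\le\eta\w V .$$
\end{enumerate}
\end{prop}

The difficulty is that $\w v$ weights both the drift and the diffusion in \eqref{eq:model}, and that it may be unbounded or vanish. We use Darcy's law to prove an isoperimetric inequality adapted to this weight.

In \S\S\ref{ssec:flat}--\ref{ssec:DG} we fix $\ell$ and $s_*\in O_\ell$, and we write $f_*,\mu_*,w_*$ for the values of $\tilde f,\tilde\mu,w$ at $s_*$. Constants may depend on $\ell$ and $s_*$, but not on $g$.

\subsection{Flat balls}\label{ssec:flat}

A \emph{Darcy triple} on a ball $B$ consists of a measurable $\sigma:B\to[0,1]$, a field $v\in L^2(B)^d$ and a vector $g\in\R^d$, such that $\div v=0$ and $\xi=\tilde\mu(\sigma)v-\tilde f(\sigma)g$ is curl-free. Let $v_B=\fint_Bv$ and $m(B)=\w{v_B}$. We say that $B$ is \emph{$\eta$-flat} if
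$$m(B)>0\qquad\text{and}\qquad\fint_B|v-v_B|^2\le\eta^2m(B)^2.$$
These notions are invariant under dilations of space, and under multiplication of $(v,g)$ by a positive constant. We denote by $\frac12B$ the concentric ball of half the radius, and we set $B_r=B(0,r)$.

\begin{lem}\label{lem:flat}
There are $\theta,\eta_0\in(0,\frac14]$, depending only on $d$, such that for every $\eta\in(0,\eta_0]$ there is $\delta\in(0,1)$ with the following property. If $B$ has radius $\rho$, is $\eta$-flat, and satisfies $\fint_B|\sigma-s_*|\le\delta$, then every ball $B'\subset\frac12B$ of radius $\theta\rho$ is $\eta$-flat, and $m(B')\ge m(B)/2$.
\end{lem}

\begin{proof}
Normalize $B=B_1$ and $m(B)=1$. Suppose first that $v$ is harmonic. Then $|v-v_B|+|\nabla v|\le C_d\,\eta$ on $\frac12B$. We can therefore fix $\theta$ and $\eta_0$ so that
\be\label{eq:harm}
m(B')\ge\tfrac34,\qquad\fint_{B'}|v-v_{B'}|^2\le\eta^2/16 .
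\ee
If the lemma fails, there are normalized counterexamples with $\sigma_n\to s_*$ in $L^1(B)$, $v_n\rightharpoonup v$ in $L^2(B)$ and $g_n\to g$. Then $\xi_n\rightharpoonup\xi=\mu_*v-f_*g$. Thus $v$ is harmonic, and $B$ is $\eta$-flat for $(v,g)$, with $m(B)=1$.

For $\chi\in C_c^\infty(B)$, the div-curl lemma gives $\int\chi(\xi_n-\xi)\cdot(v_n-v)\to0$. On the other hand, $\xi_n-\xi-\tilde\mu(\sigma_n)(v_n-v)\to0$ strongly in $L^2(B)$. Hence $v_n\to v$ in $L^2_{\rm loc}(B)$, and \eqref{eq:harm} gives a contradiction for large $n$.
\end{proof}

\subsection{A weighted isoperimetric inequality}

Given a Darcy triple and a measurable set $A$, we use as weighted perimeter the sum of total variations
$$\Pi_A=|\div(v\1_{A^c})|+|\curl(\xi\1_{A^c})|+|g|\,|\nabla\1_A|,$$
which may be infinite. The last term is omitted if $g=0$. If $\sigma\in H^1(B)$ and $u=|\sigma-s_*|$, then for $0<k'<k''$,
\be\label{eq:coarea}
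\int_{k'}^{k''}\Pi_{\{u>k\}}(B)\,dk\le C\int_{B\cap\{k'<u\le k''\}}\w v|\nabla\sigma| .
\ee
To see this, replace $\1_{\{u\le k\}}$ by $(1-(u-k)^+/\gamma)^+$. The three derivatives are then bounded by $C\gamma^{-1}\w v|\nabla\sigma|\1_{\{k<u<k+\gamma\}}$. We conclude by letting $\gamma\to0$, using lower semicontinuity and Fatou's lemma.

\begin{lem}\label{lem:per}
For every $a>0$ there is $\beta>0$ with the following property. Let $B$ be an $\eta_0$-flat ball of radius $\rho$, and let $A$ satisfy
$$|\sigma-s_*|\le\beta\ \text{ on }B\setminus A,\qquad|A\cap B|\le\tfrac12|B|,\qquad|A\cap\tfrac12B|\ge a|B|.$$
Then $\Pi_A(B)\ge\beta\,m(B)\rho^{d-1}$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $B=B_1$, $m(B)=1$ and $\beta_n\to0$, so that $\Pi_{A_n}(B)\to0$. By the relative isoperimetric inequality, $|\nabla\1_{A_n}|(B)$ is bounded from below. Hence $g_n\to0$ and $|(v_n)_B|\to1$.

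Let $X_n=v_n\1_{A_n^c}$. Since $\mu_*X_n-\xi_n\1_{A_n^c}\to0$ in $L^2(B)$, both $\div X_n$ and $\curl X_n$ tend to zero in $W^{-1,r}(B)$. By (DC), a subsequence of $X_n$ converges to a harmonic field $X$, weakly in $L^2(B)$ and strongly in $L^r_{\rm loc}(B)$. We have $\fint_B|X_n-(v_n)_B|\le\eta_0+\frac12\le\frac34$, so $X$ has nonzero mean. Being real analytic, $X$ is nonzero a.e. This contradicts the convergence in measure on $\frac12B$, because $X_n$ vanishes on a subset of $\frac12B$ of measure at least $a|B|$.
\end{proof}

Now fix $\eta\in(0,\eta_0]$, and let $\delta$ be given by Lemma~\ref{lem:flat}. Let $\beta$ be given by Lemma~\ref{lem:per} for $a=\delta\theta^d/2$. We decrease $\beta$ so that $\beta\le\min\{\eta,\delta/2\}$ and $w\ge w_*/2$ on $[s_*-\beta,s_*+\beta]$. Set $r_0=1$ and $r_j=\frac14+\theta^j$ for $j\ge1$. For a Darcy triple on $B_1$ and $j\ge1$, consider the property
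\begin{enumerate}
\item[$({\bf F}_j)$] for all $|x|\le\frac14$, the ball $B(x,\theta^j)$ is $\eta$-flat and $m(B(x,\theta^j))\ge2^{-j}$.
\end{enumerate}

\begin{lem}\label{lem:iso}
Assume $({\bf F}_j)$. Let $0<k\le\beta$ and $A=\{|\sigma-s_*|>k\}$, and suppose that $|A\cap B_{r_j}|\le\frac\delta2|B_{\theta^{j+1}}|$. Then $({\bf F}_{j+1})$ holds and, with $C$ independent of $j$ and $k$,
\be\label{eq:iso}
\int_{A\cap B_{r_{j+1}}}(1+\w v)\le C\,|A\cap B_{r_j}|^{\frac1{2d}}\;\Pi_A(B_{r_j}).
\ee
\end{lem}

\begin{proof}
Call a ball $B$ \emph{light} if $|A\cap B|\le\frac\delta2|B|$. A light ball satisfies $\fint_B|\sigma-s_*|\le\delta$.

Let $x\in B_{r_{j+1}}$, and let $x'$ be its projection on $\overline{B_{1/4}}$. Then $B(x,\theta^{j+1})\subset\frac12B(x',\theta^j)$ and $B(x',\theta^j)\subset B_{r_j}$. Both $B(x,\theta^{j+1})$ and $B(x',\theta^j)$ are light. By Lemma~\ref{lem:flat}, $B(x,\theta^{j+1})$ is $\eta$-flat, with $m\ge2^{-j-1}$. This proves $({\bf F}_{j+1})$.

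Suppose in addition that $x$ is a density point of $A$. Let $i\ge j+1$ be the first index such that $B(x,\theta^{i+1})$ is not light, and set $B^x=B(x,\theta^i)\subset B_{r_j}$. By repeated use of Lemma~\ref{lem:flat}, $B^x$ is $\eta$-flat and $m(B^x)\ge2^{-i}$. It is light, and $|A\cap\frac12B^x|\ge a|B^x|$. Lemma~\ref{lem:per} gives
$$\int_{B^x}(1+\w v)\le C\,2^im(B^x)\theta^{id}\le C(2\theta)^i\,\Pi_A(B^x).$$
Since $\theta\le\frac14$ and $a|B^x|\le|A\cap B_{r_j}|$, we have $(2\theta)^i\le\theta^{i/2}\le C|A\cap B_{r_j}|^{1/(2d)}$. By Besicovitch's theorem, a subfamily of the balls $B^x$ with bounded overlap covers almost all of $A\cap B_{r_{j+1}}$. Summing over it gives \eqref{eq:iso}.
\end{proof}

\subsection{De Giorgi's iteration}\label{ssec:DG}

In the next lemma, $g$ and $\eps\in[0,1]$ may depend on time.

\begin{lem}\label{lem:DG}
For every $\tau>0$ there is $\kappa\in(0,\delta]$ with the following property. Let $s\in L^2(-\tau,\tau;H^1(B_1))$ satisfy \eqref{eq:ent} and \eqref{eq:Psi} in $B_1\times(-\tau,\tau)$ for all $S$ with $S'(s_*)=0$. Assume that, for a.e.\ $t$, $(s,v,g)$ is a Darcy triple for which
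$$B_1\text{ is $\eta$-flat},\qquad m(B_1)=1,\qquad\fint_{B_1}|s-s_*|\le\kappa .$$
Then, for a.e.\ $t\in(-\tau/2,\tau)$, we have $|s-s_*|\le\beta$ a.e.\ in $B_{1/4}$, and $({\bf F}_j)$ holds for every $j\ge1$.
\end{lem}

\begin{proof}
Set $u=|s-s_*|$, $k_j=\beta(1-2^{-j-1})$, $t_j=-\tau(1+2^{-j})/2$ and
$$Y_j=\int_{t_j}^\tau\int_{B_{r_j}\cap\{u>k_j\}}(1+\w v).$$
The Chebyshev and Cauchy--Schwarz inequalities give $Y_0\le C\sqrt\kappa$. Lemma~\ref{lem:flat} gives $({\bf F}_1)$ for a.e.\ $t$.

Use \eqref{eq:ent} with $S(s)=((u-k_j)^+)^2$. Test it by a cutoff function equal to $1$ on $B_{r_{j+1}}\times(t_{j+1},\tau)$ and vanishing outside $B_{r_j}\times(t_j,\tau)$. Since $w(s)\ge w_*/2$ on $\{u\le\beta\}$, we find $L\ge1$, independent of $j$ and $\kappa$, such that
\be\label{eq:Cacc}
\operatorname*{ess\,sup}_{t>t_{j+1}}\big|B_{r_{j+1}}\cap\{u>k_{j+1}\}\big|+\int_{t_{j+1}}^\tau\int_{B_{r_{j+1}}\cap\{k_j<u\le\beta\}}\w v|\nabla s|\le L^{j+1}Y_j .
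\ee
Let $j$ be even. Suppose that $({\bf F}_{j+1})$ holds for a.e.\ $t>t_{j+1}$, and that
\be\label{eq:small}
L^{j+1}Y_j\le\tfrac\delta2|B_{\theta^{j+3}}|.
\ee
By \eqref{eq:Cacc}, two applications of Lemma~\ref{lem:iso} with $k=k_{j+1}$ give $({\bf F}_{j+2})$ and $({\bf F}_{j+3})$ for a.e.\ $t>t_{j+1}$. For these times and all $k\in(k_{j+1},k_{j+2})$, the same lemma gives
$$\int_{B_{r_{j+2}}\cap\{u>k_{j+2}\}}(1+\w v)\le C(L^{j+1}Y_j)^{\frac1{2d}}\,\Pi_{\{u>k\}}(B_{r_{j+1}}).$$
Average in $k$, integrate in time, and use \eqref{eq:coarea} and \eqref{eq:Cacc}. We obtain
$$Y_{j+2}\le L_1^{j+1}Y_j^{1+\frac1{2d}},$$
with $L_1\ge1$ independent of $j$ and $\kappa$.

Set $M=\max\{L_1^{2d},L\theta^{-d}\}$. Choose $\kappa$ so small that $L_1Y_0^{1/(2d)}\le M^{-2}$ and $LY_0\le\frac\delta2|B_{\theta^3}|$. Then the bound $Y_j\le M^{-j}Y_0$ implies \eqref{eq:small}, and hence $Y_{j+2}\le M^{-j-2}Y_0$. By induction over even $j$, all the properties $({\bf F}_j)$ hold for a.e.\ $t>-\tau/2$, and $Y_j\to0$.
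\end{proof}

\subsection{Proof of Proposition~\ref{prop:reg}}

Almost every $(x_0,t_0)\in\Mm$ has the following properties, where $s_*=\bar s(x_0,t_0)$ and $v_*=\bar v(x_0,t_0)$:
\begin{itemize}
\item $t_0\in\Gg$, and $x_0$ is an $L^2$ Lebesgue point of $\bar v(t_0)$, with value $v_*$;
\item $(x_0,t_0)$ is an $L^2$ Lebesgue point of $(\bar s,\overline{s^2},\bar v)$, with value $(s_*,s_*^2,v_*)$.
\end{itemize}
Fix such a point. We work in the interval $I_\ell$ containing $t_0$. Let $\eta\le\eta_0$, and let $\kappa$ be given by Lemma~\ref{lem:DG} for $\tau=\w{v_*}/2>0$.

\smallskip
\emph{Step 1: the saturation is close to $s_*$ on every time slice.}
Let $Q^\rho=B(x_0,2\rho)\times(t_0-2\rho,t_0+2\rho)$. Inequality \eqref{eq:ent} with $S(s)=(s-s_*)^2$ gives
$$\sup_{|t-t_0|<\rho}\fint_{B(x_0,\rho)}|s_n(t)-s_*|^2\le C\fint_{Q^\rho}|s_n-s_*|(1+\w{v_n})+\frac{C\eps_n}\rho .$$
As $n\to\infty$, the upper limit of the right-hand side is at most
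$$C\Big(\fint_{Q^\rho}\big(\overline{s^2}-2s_*\bar s+s_*^2\big)\Big)^{1/2}\Big(\fint_{Q^\rho}(1+\w{\bar v})^2\Big)^{1/2},$$
which tends to zero with $\rho$. We can therefore choose $R_0\le1$ such that
\be\label{eq:slices}
\limsup_n\sup_{|t-t_0|<\rho}\fint_{B(x_0,\rho)}|s_n(t)-s_*|<\kappa\qquad\forall\rho\le R_0,
\ee
and such that $B(x_0,R_0)$ is $\frac\eta2$-flat for $\bar v(t_0)$.

\smallskip
\emph{Step 2: flatness on every time slice.}
By \eqref{eq:good}, there is $\tau_0>0$ such that, for large $n$ and $|t-t_0|<\tau_0$, the ball $B(x_0,R_0)$ is $\eta$-flat for $v_n(t)$, with $m$ bounded from below. Let $R=\theta^iR_0<\tau_0$, and let $m_n(t)$ be the value of $m(B(x_0,R))$ for $v_n(t)$. Apply Lemma~\ref{lem:flat} $i$ times, using \eqref{eq:slices}. For large $n$ and $|t-t_0|<R$, the ball $B(x_0,R)$ is $\eta$-flat for $v_n(t)$, and
\be\label{eq:mn}
0<c_R\le m_n(t)\le C_R .
\ee
Since $v_n\to\bar v$ in $L^2(Q_T)$ and $(x_0,t_0)$ is a Lebesgue point of $\bar v$, we can fix $i$ so large that, for large $n$,
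\be\label{eq:length}
\frac1R\int_{t_0-R}^{t_0}m_n>\tau,\qquad\frac1R\int_{t_0}^{t_0+R}m_n>\tau .
\ee

\smallskip
\emph{Step 3: intrinsic time.}
Use the variables $x'=(x-x_0)/R$ and $t'=R^{-1}\int_{t_0}^tm_n$, and replace $(v_n,g,\eps_n)$ by $(v_n,g,\eps_n/R)/m_n(t)$. Inequalities \eqref{eq:ent} and \eqref{eq:Psi} keep their form, with $(|\nabla's|-R)^+\ge(|\nabla's|-1)^+$ in the last term of \eqref{eq:ent}. By \eqref{eq:slices}--\eqref{eq:length}, Lemma~\ref{lem:DG} applies for large $n$.

By \eqref{eq:mn}, the interval $|t'|<\tau/2$ contains the image of an interval $I\ni t_0$ independent of $n$. For a.e.\ $t\in I$, we thus have $|s_n-s_*|\le\eta$ in $B(x_0,R/4)$. Moreover, the balls $B(x,\theta^jR)$ with $|x-x_0|\le R/4$ and $j\ge1$ are $\eta$-flat, with $m\ge c_R2^{-j}$. These properties pass to the limit by Proposition~\ref{prop:comp}.

Take $B=B(x_0,\theta R)$. Given $B(x,\rho)\subset B$, choose $j\ge1$ with $\theta^{j+1}R<\rho\le\theta^jR$, and let $V$ be the mean of $\bar v(t)$ on $B(x,\theta^jR)$. Then $\w V\ge c_R2^{-j}\ge c_R\sqrt{\rho/R}$ and $\fint_{B(x,\rho)}|\bar v-V|\le\theta^{-d}\eta\w V$. Since $\eta$ is arbitrary and $\theta$ depends only on $d$, the proposition follows.\qed

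\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Local smoothing}

\begin{lem}\label{lem:smooth}
Almost every point of $\Mm$ lies in a cylinder $\Cc\subset\O\times I_\ell$, for some $\ell$, with the following properties. In $\Cc$, the function $\bar s$ takes its values in a single gap of $O_\ell$. For every open set $\Oo\subset\Cc$, there is $\phi\in X(\Oo)$ such that $\bar z+\phi$ is tame in $\Oo$, for the triple of this gap.
\end{lem}

\begin{proof}
Consider a point as in Proposition~\ref{prop:reg}, with value $s_*$ of $\bar s$, and set $w_*=w(s_*)$. Let $\Cc$ be the cylinder obtained for a small $\eta$, to be fixed below. In particular, we require that $[s_*-\eta,s_*+\eta]$ lie in the gap.

\smallskip
\emph{Step 1: smoothing in space.} We use de Rham's regularization by averages over diffeomorphisms \cite{dR}. Take $\zeta\in C^\infty(\R^{d+1};[0,1])$, positive exactly on $\Oo$, with $|\nabla_{x,t}\zeta|\le1$. For small $\gamma>0$, set $\rho=\gamma^2\zeta^2$. Then $\rho\le\operatorname{dist}(\cdot,\Oo^c)$ and $|\nabla_{x,t}\rho|\le2\gamma\sqrt\rho$.

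For $y\in B_1$, the map $\Theta(x,t)=(x+\rho(x,t)y,t)$ is a diffeomorphism equal to the identity outside $\Oo$. Let $J=I+y\otimes\nabla\rho$ be its space Jacobian matrix and $J^\sharp=(\det J)J^{-1}$. Define
$$z_y=\Big((\det J)\,\bar s\circ\Theta,\ \ J^\sharp\big(\bar F\circ\Theta-\p_t\rho\,(\bar s\circ\Theta)\,y\big),\ \ J^\sharp\,\bar v\circ\Theta,\ \ J^{\rm T}\bar\xi\circ\Theta\Big).$$
The first two components are the space-time Piola transform of $(\bar s,\bar F)$. The third is the Piola transform of $\bar v$ in space, and the last is the pullback of a gradient. Thus $z_y$ solves \eqref{eq:L}, and $z_y-\bar z\in X(\Oo)$.

Let $z^1=(s^1,F^1,v^1,\xi^1)$ be the average of $z_y$ against a fixed smooth probability density with compact support in $B_1$. Then $z^1-\bar z\in X(\Oo)$. In $\Oo$, the value $z^1(x,t)$ is the integral of $\bar z(\cdot,t)$ against a kernel that is smooth in all the variables. Since $\bar z\in L^\infty(0,T;L^2(\O))$, the field $z^1$ and its space derivatives are locally bounded in $\Oo$. By Proposition~\ref{prop:comp}, $s^1$, $v^1$ and $\xi^1$ are essentially continuous at every $(x,t)\in\Oo$ with $t\in\Gg$.

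For $(x,t)\in\Oo$, let $V$ be given by Proposition~\ref{prop:reg}(ii) for the ball $B(x,\rho(x,t))$. We have $|J-I|\le2\gamma$ and $|\p_t\rho|\le2\gamma\w V/c$. Together with Proposition~\ref{prop:reg} and \eqref{eq:Fbar}, this gives
\begin{gather*}
|s^1-s_*|\le o(1),\qquad|v^1-V|+|\xi^1-\tilde\mu(s_*)V+\tilde f(s_*)g|\le o(1)\w V,\\
|F^1-\tilde\Phi(s_*,V)|\le(w_*+o(1))\w V.
\end{gather*}
Here $o(1)$ is uniform in $(x,t)$ and in $\Oo$, and it is made small by choosing first $\eta$ and then $\gamma$. We fix them so that $z^1\in\Gamma(s_*,2w_*)$ a.e.\ in $\Oo$.

\smallskip
\emph{Step 2: smoothing the flux in time.} Let $\Oo'$ be the union of the open sets $G\Subset\Oo$ such that
$$m_G:=\operatorname*{ess\,inf}_G\w{v^1}>0,\qquad\operatorname*{ess\,osc}_Gv^1\le w_*m_G/3.$$
It has full measure in $\Oo$. For a.e.\ pair of points $y,y'$ in such a set $G$,
\be\label{eq:convex}
|F^1(y')-\tilde\Phi(s_*,v^1(y))|\le3w_*\w{v^1(y)} .
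\ee
Let $(\chi_k)_{k\ge2}$ be a locally finite smooth partition of unity on $\Oo'$, with each $\chi_k$ compactly supported in such a set $G_k$. Let $\varrho_k$ be a mollifier in time. Let $H_k$ be the compactly supported function such that $H_k'=\varrho_k-\delta_0$; it satisfies $|H_k|\le1$. With convolutions in time, set
$$Y_k=\chi_k\,(H_k*F^1),\qquad\phi_k=(-\div Y_k,\ \p_tY_k,\ 0,\ 0)\in X(\Oo).$$
Then $\p_tY_k=\chi_k(\varrho_k*F^1-F^1)+R_k$, where $R_k=\p_t\chi_k\,(H_k*F^1)$. The functions $\div Y_k$ and $R_k$ are continuous, and they tend uniformly to zero with the width of $\varrho_k$. Choose this width so small that only values of $F^1$ in $G_k$ are involved, and that
$$\|\phi_k\|_{L^2}\le2^{-k},\qquad|\div Y_k|+|R_k|\le2^{-k}w_*\min\{1,m_{G_k}\}.$$
Let $z^2=z^1+\sum_k\phi_k$, so that $z^2-\bar z\in X(\Oo)$. In $\Oo'$, the flux of $z^2$ is $\sum_k\chi_k(\varrho_k*F^1)+\sum_kR_k$, which is continuous. Hence $z^2$ is essentially continuous a.e.\ in $\Oo$. By \eqref{eq:convex}, we have $z^2\in\Gamma(s_*,4w_*)$ a.e.\ in $\Oo$. Lemma~\ref{lem:w} shows that $z^2$ is tame.
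\end{proof}

\subsection{Conclusion of the proof}

If $g=0$ and $q=0$, we take $s=s_0$, $v=0$ and $p=0$. We exclude this case from now on.

Countably many cylinders $\Cc_i$ given by Lemma~\ref{lem:smooth} cover almost all of $\Mm$. So do the disjoint open sets $\Oo_i=\Cc_i\setminus\bigcup_{j<i}\overline{\Cc_j}$. Let $\bP_i$ be the triple attached to $\Cc_i$. Lemma~\ref{lem:smooth} and Proposition~\ref{prop:ci} give $\phi_i\in X(\Oo_i)$ such that $\bar z+\phi_i\in K(\bP_i)\subset K$ a.e.\ in $\Oo_i$. By \eqref{eq:null} and \eqref{eq:coer},
$$\int_{\Oo_i}|\phi_i|^2\le C\int_{\Oo_i}(1+|\bar z|^2).$$
Hence the series $z=(s,F,v,\xi)=\bar z+\sum_i\phi_i$ converges in $L^2(Q_T)$. Since $\bar z\in K$ outside $\Mm$, we have $z\in K$ a.e.\ in $Q_T$, that is,
$$0\le s\le1,\qquad F=\Phi(s,v),\qquad\xi=\mu(s)v-f(s)g .$$
Each $\phi_i$ solves \eqref{eq:L} and has compact support in $Q_T$. Therefore $z$ satisfies \eqref{eq:weak-v} and \eqref{eq:weak-s}, and $\xi=-\nabla p$ with $p(t)\in H^1(\O)$ of mean zero. The elliptic estimate bounds $v(t)$ in $L^2$ and $p(t)$ in $H^1$, uniformly in $t$. Thus $(s,v,p)$ is a weak solution.

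\smallskip
In $\Oo_i$, both $s$ and $\bar s$ lie in the closure of the same gap. The gaps of $O_\ell$ have length at most $2^{-\ell}$. Hence $|s-\bar s|\le2^{-\ell}$ a.e.\ in $\O$ for a.e.\ $t<2^{-\ell}T$, and for every such $t$ by weak continuity. Together with Proposition~\ref{prop:comp}, this proves (i).

\smallskip
Let $k\in[0,1]\setminus O$. The gap attached to $\Oo_i$ lies on one side of $k$. In $\Oo_i$, the entropy and the entropy flux of $z$ in \eqref{eq:Kr} are therefore equal to
$$\pm\big(s-k,\ F-f(k)v-h(k)g\big),$$
with a constant sign. This is also true at the points where $s=k$, since $F=\Phi(k,v)$ there. The same formula, with the same sign, holds for $\bar z$. As $\phi_i$ solves \eqref{eq:L}, the left-hand side of \eqref{eq:Kr} takes the same value for $z$ and for $\bar z$. Proposition~\ref{prop:sub} now gives (iii), and it gives (ii) provided $\w{\bar v}>0$ a.e.

This last property is obvious if $g\ne0$. Let $g=0$ and $d=2$. Since $q\neq0$, the potential $\bar p(t)$ of $-\bar\xi(t)$ is a nonconstant solution of $\div(\tilde\mu(\bar s)^{-1}\nabla\bar p)=0$. In a connected planar domain, a nonconstant solution of a uniformly elliptic equation in divergence form with bounded measurable coefficients has a nonzero gradient a.e. Indeed, it is locally the real part of a nonconstant quasiregular map, whose Jacobian is positive a.e.\ \cite[Ch.~3, 5 and 16]{AIM}. Thus $\bar v\neq0$ a.e., and the proof is complete.\qed

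\section{Application to heterogeneous media}\label{sec:hetero}

Consider a porosity $\omega$ and a symmetric permeability tensor $\K$, both bounded and uniformly positive. Assume that they are locally constant on an open set $\O_0\subset\O$ of full measure. No regularity is required of the interfaces. The system becomes
\be\label{eq:hetero}
\omega\,\p_ts+\div\big(f(s)v+h(s)\K g\big)=0,\quad\div v=0,\quad\mu(s)\K^{-1}v-f(s)g=-\nabla p .
\ee
Definition~\ref{def:weak} and \eqref{eq:Kr} are modified accordingly: $\Phi(s,v)=f(s)v+h(s)\K g$, and the terms containing $\p_t\varphi$ or $\varphi(\cdot,0)$ carry the weight $\omega$.

\begin{thm}
Theorem~\ref{thm:main} holds for \eqref{eq:hetero}, the test functions in \eqref{eq:Kr} being supported in $\O_0\times[0,T)$.
\end{thm}

\begin{proof}
On each component of $\O_0$, the change of variables
$$x=\K^{1/2}x',\quad t=\omega t',\quad(F,v)=(\K^{1/2}F',\K^{1/2}v'),\quad\xi=\K^{-1/2}\xi',\quad g'=\K^{1/2}g$$
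turns \eqref{eq:hetero} into \eqref{eq:BL} with gravity $g'$. The functions $\tilde f,\tilde h,\tilde\mu,w$ do not depend on the gravity. We define $V[\sigma]$ with $\tilde\mu(\sigma)\K^{-1}$ in place of $\tilde\mu(\sigma)$. In \eqref{eq:approx}, we use $\omega\,\p_ts$ and the flux
$$\tilde f(s)v+\tilde h(s)\K g-w(s)\big(|v'|+|g'|\big)\K^{1/2}Z(\K^{1/2}\nabla s)-\eps\K\nabla s,$$
which is the flux of \eqref{eq:approx} in the primed variables.

The proofs of \eqref{eq:stab}, of the existence of $s$ and of the bounds $0\le s\le1$ are unchanged, with the $L^2$ scalar product weighted by $\omega$. Inequality \eqref{eq:ent} holds in the primed variables on each component of $\O_0$. Testing by $s\varphi$ with $\varphi\in C_c^\infty(\O_0)$ gives \eqref{eq:diss} on compact subsets of $\O_0$. Testing by $s$ gives $\eps\|\nabla s\|_{L^2}^2\le C(1+\|\nabla s\|_{L^2})$. Hence $\eps\nabla s$ is bounded in $L^2(Q_T)$, and it tends weakly to zero by the local estimate.

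Exhausting $\O_0$ by compact sets, we obtain \eqref{eq:diss} with a weight that is continuous and positive on $\O_0$. We insert this weight in the definition of $\Gg$. The proofs of Propositions~\ref{prop:comp} and~\ref{prop:sub} then apply, with the balls and the test functions for \eqref{eq:ent} taken in $\O_0$. The constructions of \S\ref{sec:reg} and \S\ref{sec:proof} are local, and we perform them in the primed variables, near almost every point of $\Mm\cap(\O_0\times(0,T))$. Finally, the planar result quoted from \cite{AIM} covers the matrix $\tilde\mu(\bar s)^{-1}\K$.
\end{proof}

\end{document}
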